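\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\tL}{\widetilde{L}^\infty}
\newcommand{\LL}{L^\infty_tL^2_x}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\lambda}

\begin{document}
\title[The sharp local theory of the Zakharov system]{Physical Space Estimates along Curves and the Sharp Local Theory of the Zakharov System in Dimensions $d\le 3$}
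\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all Sobolev exponents for which the Zakharov system on $\R^d$, $d\le3$, is locally well-posed with an analytic flow. In three dimensions the range contains the scaling critical space $L^2\times H^{-1/2}\times H^{-3/2}$, for large data without symmetry. The proof does not use Bourgain spaces. It rests on a weighted estimate of Stein--Tomas type for the Schr\"odinger equation, which holds for all weights whose square is transported at speed at most one. The local energy balance shows that the wave component is such a weight.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For many semilinear dispersive equations the admissible Sobolev exponents are known except on the boundary of a region, where some estimate loses a logarithm. The three-dimensional Zakharov system is an example. In this paper we remove the loss by an argument in physical space.

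We study the Cauchy problem
\begin{equation}\label{Z}
\begin{cases}
i\partial_tE+\Delta E=nE,\\
\partial_t^2n-\Delta n=\Delta|E|^2,\\
(E,n,\partial_tn)|_{t=0}=(E_0,n_0,n_1)\in \HH^{s,l}:=H^s(\R^d)\times H^l(\R^d)\times H^{l-1}(\R^d),
\end{cases}
\end{equation}
with $E$ complex and $n$ real. It describes Langmuir waves in a plasma \cite{Zak}.

The low-regularity theory goes back to Bourgain--Colliander \cite{BC} and Ginibre--Tsutsumi--Velo \cite{GTV}. Bejenaru--Herr--Holmer--Tataru \cite{BHHT} proved local well-posedness at $(s,l)=(0,-\frac12)$ for $d=2$. For $d=3$, Bejenaru--Herr \cite{BH} treated the range $l>-\frac12$, $l\le s\le l+1$, $2s>l+\frac12$. Hu--Tu--Zhou \cite{HTZ} proposed a physical space approach to the point $(0,-\frac12)$ for $d=2$ and to the half-line $l=s-\frac12$, $s>0$, for $d=3$. The largest known open region for $d\le3$ is due to Sanwal \cite{San}. It is the interior of the set
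\begin{equation}\label{region}
l\ge-\tfrac12,\qquad \max\left\{l-1,\tfrac l2+\tfrac14\right\}\le s\le l+2 .
\end{equation}
Chen--Wu \cite{CW} added the half-line $l=s+1$, $s\ge2$, for $d=2,3$. The scaling critical point $(0,-\frac12)$ for $d=3$ is stated as an open problem in \cite{San}. Kato and Kinoshita have treated small radial data there, globally in time (see the account in \cite{Wang}). For $d\ge4$ the exact range was found by Candy--Herr--Nakanishi \cite{CHN}. For negative results we refer to \cite{Hol,BHHT,DS,CHN,Gru}.

Our result settles the remaining dimensions. Let $\mathcal D_1=\mathcal D_2$ be the set \eqref{region}, and let
\[
\mathcal D_3=\mathcal D_2\setminus\left\{(\tfrac32,-\tfrac12),(\tfrac32,\tfrac52)\right\}.
\]
For rough solutions, $nE$ means the distributional limit of $P_{\le N}n\,P_{\le N}E$, where $P_{\le N}$ is a smooth frequency cutoff.

\begin{theorem}\label{main}
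Let $d\in\{1,2,3\}$ (the class $X(T)$ is defined in Section \ref{sec:main}).
\begin{enumerate}
\item Let $(s,l)\in\mathcal D_d$. Every point of $\HH^{s,l}$ has a neighborhood $\mathcal U$ and a time $T>0$ such that, for all data in $\mathcal U$, \eqref{Z} has a unique solution with
\[
(E,n,\partial_tn)\in C([0,T];\HH^{s,l}),\qquad (E,n)\in X(T).
\]
The flow map $\mathcal U\to C([0,T];\HH^{s,l})$ is real analytic, and $H^\infty$ data give $H^\infty$ solutions. Unless $d=3$ and $l=-\frac12$, one can take for $\mathcal U$ any ball.
\item Let $(s,l)\notin\mathcal D_d$. There is no $T>0$ for which the flow of smooth solutions extends to a $C^2$ map from a neighborhood of $0$ in $\HH^{s,l}$ to $C([0,T];\HH^{s,l})$.
\end{enumerate}
In particular, the $3d$ Zakharov system is locally well-posed in $L^2\times H^{-1/2}\times H^{-3/2}$.
\end{theorem}

The new content is part (1) on the boundary of \eqref{region}. Part (2) uses examples of the kind found in \cite{Hol,BHHT,CHN}, and we include its short proof. It does not exclude a merely continuous flow outside $\mathcal D_d$. For $d=3$, $l=-\frac12$ the time $T$ depends on the profile of the data, as one expects at a critical regularity. We make no claim about unconditional uniqueness or long-time behavior.

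Let us explain the idea for $d=3$. The main task is to bound $\int nE\overline{E'}\,dxdt$ with a gain of exactly $\la^{-1/2}$ when $E,E'$ have frequency $\la$. If $n$ belonged to $L^2_xL^\infty_t$, it would suffice to place $E,E'$ in $L^4_xL^2_t$. The latter norm is controlled by the Stein--Tomas theorem \cite{Tom} and the resolvent bound of Kenig--Ruiz--Sogge \cite{KRS}; compare Ruiz--Vega \cite{RV}. A wave does not lie in $L^2_xL^\infty_t$ without loss of derivatives, but its energy travels along curves of speed at most one. We therefore replace the lines $x=\mathrm{const}$ in these mixed norms by all such curves. In time $R\le1$ a curve moves by at most $R$, which is less than the width $R^{1/2}$ of a Schr\"odinger wave packet. For this reason the Stein--Tomas bound survives (Theorem \ref{ST}).

Playing the balance law of the wave against Schr\"odinger local smoothing is the idea of \cite{HTZ}, where a div-curl lemma is used for it. We use instead a ghost weight in the spirit of Alinhac \cite{Ali}. The summation in Theorem \ref{ST} follows the scheme of Bak--Seeger \cite{BS}. The use of fractional time derivatives and of an $L^2_{t,x}$ bound on $(i\partial_t+\Delta)E$ to cover unbalanced exponents is adapted from \cite{CHN}. All estimates that we need are proved below.

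We work with a reduced system. Put $g=P_1n_1$ and $m_0=-\nabla\Delta^{-1}(1-P_1)n_1\in H^l$. The wave equation in \eqref{Z} is equivalent to
\[
\partial_tn+\dv m=g,\qquad \partial_tm+\nabla n=-\nabla|E|^2,\qquad m(0)=m_0 .
\]
For a dyadic number $0<c\le1$ set
\begin{equation}\label{scale}
u=e^{-t}c^{3/2}E(c^2t,cx),\qquad U=e^{-2t}c^2\,(n,m)(c^2t,cx),\qquad g_c=c^4g(cx).
\end{equation}
From now on $(n,m)$ denotes the components of $U$. Define
\[
\cA(n,m)=(\dv m,\nabla n),\qquad \cL=i\partial_t+\Delta+i,\qquad \cM=\partial_t+2+c\cA ,
\]
and fix a real $\chi\in C_c^\infty(\R)$ equal to $e^{2t}$ on $[-1,1]$. Then \eqref{Z} on $[0,c^2]$ becomes
\begin{equation}\label{red}
\cL u=\chi nu,\qquad \cM U=(e^{-2t}g_c,\,-\nabla|u|^2),\qquad 0\le t\le1 .
\end{equation}
The operator $\cA$ is skew-adjoint, so $\cL^{-1}$ and $\cM^{-1}$ are bounded Fourier multipliers on $L^2(\R^{1+d})$. Part (1) of Theorem \ref{main} will follow from the next proposition. The spaces $\cH^s$, $\bS$, $\bW$ are defined in Section \ref{sec:spaces}.

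\begin{proposition}\label{prop}
Let $(s,l)\in\mathcal D_d$ and $\zeta\in C_c^\infty(\R)$. The following bounds hold uniformly in $c$.
\begin{enumerate}
\item[(a)] $\|\zeta(t) e^{it\Delta}f\|_{\bS}\lesssim\|f\|_{\cH^s}$ and $\|\zeta(t) e^{-ct\cA}U_0\|_{\bW}\lesssim\|U_0\|_{H^l}$.
\item[(b)] If $v=\cL^{-1}(\chi nu)$, then $\|v\|_{\bS}+\|v\|_{C_b(\R;H^s)}\lesssim\|n\|_{\bW}\|u\|_{\bS}$.
\item[(c)] If $(n,m)=\cM^{-1}(0,\nabla(u\overline{u'}))$, then $\|n\|_{\bW}+\|m\|_{C_b(\R;H^l)}\lesssim\|u\|_{\bS}\|u'\|_{\bS}$.
\end{enumerate}
\end{proposition}

\section{Preliminaries}

Throughout, $d\le3$. Implicit constants may depend on $d,s,l$ and on fixed cutoffs, but not on $c$. The letters $\la,\mu,\nu,\sigma,\kappa$ denote dyadic numbers $\ge1$. We write $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\R^{1+d})$, and $\delta_hu(t,x)=u(t+h,x)-u(t,x)$. The symbol $q_\la$ stands for a sequence with $\|q\|_{\ell^2}\lesssim1$, which may change from line to line.

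Let $\phi\in C_c^\infty(\R)$ be even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $P_{\le\la}$ and $Q_{\le\la}$ be the multipliers $\phi(|\xi|/\la)$ and $\phi(|\tau|^{1/2}/\la)$, and let $\Pi_{\le\la}=P_{\le\la}Q_{\le\la}$. Put $P_1=P_{\le1}$ and $P_\la=P_{\le\la}-P_{\le\la/2}$ for $\la\ge2$, and define $Q_\la$, $\Pi_\la$ in the same way. We write $u_\la=\Pi_\la u$. Its Fourier support lies in
\[
\Omega_\la=\{\la/2\le\max(|\xi|,|\tau|^{1/2})\le2\la\},
\]
with no lower bound if $\la=1$. Note that $\max(|\xi|,|\tau|^{1/2})$ is subadditive. The symbol $-\tau-|\xi|^2+i$ of $\cL$ has modulus at least $1$, and
\begin{equation}\label{ell}
\big|\tau+|\xi|^2\big|\gtrsim\la^2\quad\text{on }\Omega_\la\cap\{|\xi|\le\la/8\}\text{ and on }\Omega_\la\cap\{|\tau|^{1/2}\le\la/4\}\qquad(\la\ge2).
\end{equation}
On the second of these sets $|\xi|\sim\la$.

\subsection{Norms along curves}

Let $\Gamma$ be the set of $1$-Lipschitz curves $\gamma\colon\R\to\R^d$. For continuous $\psi$ and measurable $w,u,G$ on $\R^{1+d}$ define
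\begin{align*}
\|\psi\|_Z&=\sup_{\gamma\in\Gamma}\|\psi(t,\gamma(t))\|_{L^2_t},&
\|w\|_W&=\sup_{\|\psi\|_Z\le1}\|w\psi\|_2,\\
\|u\|_Y&=\sup_{\|w\|_W\le1}\big\||w|^{1/2}u\big\|_2,&
\|G\|_{W'}&=\sup_{\|w\|_W\le1}\|wG\|_{L^1_{t,x}}.
\end{align*}
These norms are monotone in the absolute value and invariant under translations. Hence convolutions with finite measures act boundedly on them. This applies to all the projections above. By definition and Cauchy--Schwarz,
\begin{equation}\label{holder}
\|w\psi\|_2\le\|w\|_W\|\psi\|_Z,\qquad \|\psi f\|_{W'}\le\|\psi\|_Z\|f\|_2,\qquad \|uu'\|_{W'}\le\|u\|_Y\|u'\|_Y .
\end{equation}
Using functions $\psi=\psi(t)$, constant curves, and weights $w=w(x)$, we find
\begin{equation}\label{emb}
\|w\|_{\LL}\le\|w\|_W\le\|w\|_{L^2_xL^\infty_t},\qquad \|u\|_{L^4_xL^2_t}\le\|u\|_Y\le\|u\|_{L^2_tL^4_x}.
\end{equation}

\begin{lemma}[Bernstein inequalities]\label{bern}
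If $u$ has Fourier support in $\{|\xi|\le2\sigma,\ |\tau|\le4\la^2\}$, then
\begin{gather*}
\|u\|_Z\lesssim\sigma^{d/4}\|u\|_Y,\qquad \|u\|_Y\lesssim\sigma^{d/4}\|u\|_2,\qquad \|u\|_W\lesssim\la\|u\|_2,\\
\|u\|_{L^4_xL^\infty_t}\lesssim\la\|u\|_Y,\qquad \|u\|_{L^4_{t,x}}\lesssim\la^{1/2}\|u\|_Y .
\end{gather*}
\end{lemma}

\begin{proof}
Write $u=h*_xu$ with $\|h\|_{L^1}\lesssim1$ and $\|h\|_{L^2}\lesssim\sigma^{d/2}$. For $\gamma\in\Gamma$ we get $\int|u(t,\gamma(t))|^2dt\lesssim\int w|u|^2dxdt$, where $w(t,x)=|h(\gamma(t)-x)|$. Since $\gamma-y\in\Gamma$ for all $y\in\R^d$, we have $\|w\|_W\le\|h\|_{L^2}$. This proves the first bound. The others follow from \eqref{emb} and the usual Bernstein inequality in $x$ or in $t$.
\end{proof}

\subsection{Iteration spaces}\label{sec:spaces}

The dyadic norms are
\[
\|u\|_{S_\la}=\la^{1/4}\|u\|_Y+\la^{-2}\|\nabla\cL u\|_2,\qquad
\|n\|_{W_\la}=\|n\|_W+\|n\|_2+\la^{-1}\|\partial_tn\|_2 .
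\]
If $u$ has Fourier support in $\Omega_\la$ and $\la\ge8$, then \eqref{ell} gives
\begin{equation}\label{slow}
\|Q_{\le\la/8}u\|_2\lesssim\la^{-3}\|\nabla\cL Q_{\le\la/8}u\|_2\lesssim\la^{-1}\|u\|_{S_\la}.
\end{equation}

Let $\cH^s\supset H^s$ be the space with norm $\|\varpi\widehat f\|_{L^2}$, where $\varpi(\xi)=\min(1,|\xi|)^{d/4}\langle\xi\rangle^s$. By the Sobolev and Bernstein inequalities it controls $P_1f$ in $L^4\cap L^\infty$. This weaker norm at low frequencies makes rescaled data small. For $H=H^s$ or $\cH^s$ put $\|u\|_{\tL H}^2=\sum_\sigma\|P_\sigma u\|_{L^\infty_tH}^2$.

Given $(s,l)\in\mathcal D_d$, note that $s\ge0$, and set $k=\min\{l,s-\frac12\}\ge-\frac12$ and
\[
\alpha=\begin{cases}0,& s<k+1,\\ \frac34s-\frac18,& s\ge k+1,\ d=3,\ l=-\frac12,\\ s-l-1,&\text{otherwise},\end{cases}
\qquad
\beta=\begin{cases}s-1,& l<s,\\ \max\{l-1,-\frac14\},& l\ge s.\end{cases}
\]
If $s\ge k+1$ then $k=l$. One checks directly that $0\le\alpha\le1$, that $s+l>0$ whenever $\alpha\ge\frac12$, and that
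\begin{equation}\label{alpha}
k+\tfrac12\le s-\alpha\le k+1,\qquad s-2\alpha\ge-k-1 .
\end{equation}
When $d=3$ and $k=-\frac12$, the last two inequalities in \eqref{alpha} are strict, because then $s<\frac32$.

Let $\bS$ and $\bW$ be the Banach spaces of functions in $C(\R;\cH^s)$ and $C(\R;H^l)$ with finite norms
\begin{align*}
\|u\|_{\bS}&=\big\|\la^{s-\alpha}\|u_\la\|_{S_\la}\big\|_{\ell^2}+\Big\|\la^{s-2\alpha}\sup_{h\ne0}\frac{\|\delta_hu_\la\|_{S_\la}}{|h|^\alpha}\Big\|_{\ell^2}+\|u\|_{\tL\cH^s}+\|\nabla\cL u\|_{L^2_tH^{\beta-1}},\\
\|n\|_{\bW}&=\big\|\mu^k\|n_\mu\|_{W_\mu}\big\|_{\ell^2}+\big\|\mu^{k-1}\|\partial_tn_\mu\|_{W_\mu}\big\|_{\ell^2}+\|n\|_{\tL H^l}.
\end{align*}
The last term of $\|u\|_{\bS}$ is included only when $l\ge s$. At the critical point $(0,-\frac12)$ we simply have $k=l$ and $\alpha=0$.

We also need the Sobolev product law in the following form.

\begin{lemma}\label{product}
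Let $s_1+s_2>0$. Assume $r\le\min(s_1,s_2)$ and $r\le s_1+s_2-\frac d2$, with at least one of these two inequalities strict. Then $\|ff'\|_{\tL H^r}\lesssim\|f\|_{\tL\cH^{s_1}}\|f'\|_{\tL\cH^{s_2}}$.
\end{lemma}

\begin{proof}
Apply Bony's decomposition. In the high-low terms put the low factor in $L^\infty_x$. The hypotheses give $\la^{r-s_1}\sum_{\nu\le\la}\nu^{d/2-s_2}\lesssim1$, and likewise with $s_1,s_2$ exchanged. In the high-high terms of frequency $\la$ with output frequency $\sigma$, Bernstein's inequality gives the summable factor $\sigma^{r+d/2}\la^{-s_1-s_2}\le(\sigma/\la)^{s_1+s_2}$. If both frequencies are $O(1)$, use $L^4\cdot L^4\subset L^2$.
\end{proof}

\section{Refined Strichartz Estimates}

Call $\omega\in C^\infty(\R\setminus\{0\})$ a \emph{time symbol} if $|t^j\omega^{(j)}(t)|\le C_{j,N}\langle t\rangle^{-N}$ for all $j,N\ge0$. The constants below depend on finitely many $C_{j,N}$. For $R\in2^{\mathbb Z}$ put $\omega_R(t)=\omega(t)(\phi(t/R)-\phi(2t/R))$, which is supported in $R/2\le|t|\le2R$. Let $G_d(t,x)=(4\pi it)^{-d/2}e^{i|x|^2/4t}$ be the Schr\"odinger kernel, and $G_0=1$.

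\begin{lemma}[Dispersion between two curves]\label{curves}
Let $\omega$ be a time symbol and $\gamma,\gamma'\in\Gamma$. The operator with kernel
\[
\omega_R(t-t')\,(\nabla_xG_d)\big(t-t',\gamma(t)-\gamma'(t')\big)
\]
has norm $O(R^{-1})$ on $L^2(\R)$, uniformly in $\gamma,\gamma'$.
\end{lemma}

\begin{proof}
The kernel vanishes for $|t-t'|>2R$, so it suffices to bound its restriction to $I\times I$, where $I=[t_0-3R,t_0+3R]$. After a rotation, $\gamma(t_0)-\gamma'(t_0)=R\varrho\,e_1$ with $\varrho\ge0$. On $I\times I$ write
\[
t-t'=Rr,\qquad x:=\gamma(t)-\gamma'(t')=R(\varrho e_1+y).
\]
Then $|y|\le6$. Each of $r$ and $y$ is the sum of a function of $t$ and a function of $t'$.

If $\varrho\le100$, the kernel is $O(R^{-d/2}\langle R\rangle^{-N})$. The norm is then $O(R^{1-d/2}\langle R\rangle^{-N})=O(R^{-1})$.

Let $\varrho>100$, and write $x=(x_1,x_\perp)$. Since $\nabla G_d(t,x)=\frac{ix}{2t}G_{d-1}(t,x_\perp)G_1(t,x_1)$, the kernel equals
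\begin{equation}\label{factor}
\varrho R^{-\frac{d-1}2}H(r,y)\,G_1(t-t',x_1),
\end{equation}
where
\[
H(r,y)=\omega_R(Rr)\,\frac{i(e_1+y/\varrho)}{2r}\,(4\pi ir)^{-\frac{d-1}2}e^{iR|y_\perp|^2/4r}\,\phi(|y|/6).
\]
The function $H$ is smooth and supported in a fixed compact set. Its derivatives are $O(\langle R\rangle^{-N})$, because the decay of $\omega$ absorbs the powers of $R$ produced by the exponential. Hence $\|H\|_{L^\infty}\lesssim\|\widehat H\|_{L^1}\lesssim\langle R\rangle^{-N}$.

Choose a real $b\in C_c^\infty(\R)$ equal to $1$ on $\frac18\le|\xi|\le2$ and supported in $\frac1{16}\le|\xi|\le4$. Split
\[
2\pi G_1(t-t',x_1)=\int e^{i(x_1\xi-(t-t')\xi^2)}b(\xi/\varrho)^2d\xi+\int e^{i(x_1\xi-(t-t')\xi^2)}\big(1-b(\xi/\varrho)^2\big)d\xi=:J_1+J_2 .
\]
On the support of $H$ we have $|x_1-R\varrho|\le0.06R\varrho$ and $\frac12\le|r|\le2$. So the derivative of the phase in $J_2$ has size $\gtrsim R(\varrho+|\xi|)$. One integration by parts gives $|J_2|\lesssim(R\varrho)^{-1}$. Thus $HJ_2$ has norm $O(\varrho^{-1}\langle R\rangle^{-N})$ on $L^2(I)$.

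The term $J_1$ is the kernel of $\mathcal E_\gamma\mathcal E_{\gamma'}^*$, where
\[
\mathcal E_\gamma f(t)=\int e^{i(\gamma_1(t)\xi-t\xi^2)}b(\xi/\varrho)f(\xi)\,d\xi .
\]
We have $|\gamma_1(t)-\gamma_1(t')|\le|t-t'|$, while $|\xi|\ge\varrho/16>6$ on the support of $b(\xi/\varrho)$. Integrating by parts in $\xi$, we see that the kernel of $\mathcal E_\gamma\mathcal E_\gamma^*$ is $O(\varrho\langle\varrho^2(t-t')\rangle^{-2})$. By Schur's test $\|\mathcal E_\gamma\|^2\lesssim\varrho^{-1}$, and so $J_1$ has norm $O(\varrho^{-1})$. By Fourier inversion, $H$ is a superposition of plane waves in $(r,y)$. Each plane wave is a unimodular function of $t$ times a unimodular function of $t'$. Therefore $HJ_1$ has norm $O(\varrho^{-1}\|\widehat H\|_{L^1})$.

Altogether \eqref{factor} has norm $O(R^{-(d-1)/2}\langle R\rangle^{-N})$. This is $O(R^{-1})$ because $d\le3$.
\end{proof}

\begin{theorem}[Stein--Tomas estimate with moving weights]\label{ST}
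Let $\omega$ be a time symbol, $p\in C_c^\infty(\R^d\setminus\{0\})$, and
\[
\cK F(t)=\int\omega(t-t')e^{i(t-t')\Delta}p(D/\la)F(t')\,dt' .
\]
If $\|w\|_W\le1$, then $\|\cK(|w|^{1/2}f)\|_Y\lesssim\la^{-1/2}\|f\|_2$.
\end{theorem}

\begin{proof}
Two weights $w,w'$ are both dominated by $|w|+|w'|$. So it suffices to show that $|w|^{1/2}\cK|w|^{1/2}$ has norm $O(\la^{-1/2})$ on $L^2(\R^{1+d})$. Let $1_j$ be the indicator of $\{2^j\le|w|<2^{j+1}\}$, so that $\|1_j\|_W\le2^{-j}$. Let $\cK_R$ be the operator $\cK$ with $\omega_R$ in place of $\omega$, and let $\Theta_R(t,x)$ be its convolution kernel. Clearly $\|\cK_R\|\lesssim R$.

We can write $p(D/\la)=\la^{-1}\sum_ah_a*\partial_{x_a}$ with Schwartz functions $h_a$ that are bounded in $L^1$. Since $\Gamma$ is translation invariant, Lemma \ref{curves} shows that the kernel $\Theta_R(t-t',\gamma(t)-\gamma'(t'))$ has norm $O((\la R)^{-1})$ on $L^2(\R)$. Fix $\gamma\in\Gamma$ and $\eta\in C_c(\R)$, and put
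\[
\psi(t',x')=\int\eta(t)\,\Theta_R(t-t',\gamma(t)-x')\,dt .
\]
Then $\|\psi\|_Z\lesssim(\la R)^{-1}\|\eta\|_{L^2}$. By \eqref{holder},
\[
\Big|\int\eta(t)\,\cK_R(1_{j'}f)(t,\gamma(t))\,dt\Big|=\Big|\int\psi\,1_{j'}f\,dx'dt'\Big|\lesssim2^{-j'}(\la R)^{-1}\|\eta\|_{L^2}\|f\|_2 .
\]
Thus $\|\cK_R(1_{j'}f)\|_Z\lesssim2^{-j'}(\la R)^{-1}\|f\|_2$. Using \eqref{holder} once more,
\begin{equation}\label{disp}
\|1_j\cK_R1_{j'}\|\lesssim2^{-j-j'}(\la R)^{-1}.
\end{equation}
In particular
\begin{equation}\label{diag}
\|1_j\cK1_j\|\lesssim\sum_R\min\{R,2^{-2j}(\la R)^{-1}\}\lesssim2^{-j}\la^{-1/2}.
\end{equation}

Now $R^{-1}\cK_R^*\cK_R=R^{-1}\cK_R\cK_R^*$ is again an operator of the form $\cK$. It has $|p|^2$ in place of $p$, and $R^{-1}\int\overline{\omega_R(t')}\omega_R(t+t')\,dt'$ in place of $\omega$. The latter function is a time symbol, uniformly in $R$. Applying \eqref{diag} to this operator gives
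\[
\|\cK_R1_j\|+\|1_j\cK_R\|\lesssim R^{1/2}2^{-j/2}\la^{-1/4}.
\]
Combining this with \eqref{disp}, we obtain
\begin{align*}
\|1_j\cK1_{j'}\|&\lesssim\sum_R\min\big\{R^{1/2}2^{-\max(j,j')/2}\la^{-1/4},\ 2^{-j-j'}(\la R)^{-1}\big\}\\
&\lesssim\la^{-1/2}\,2^{-(j+j')/2}\,2^{-|j-j'|/6}.
\end{align*}
Schur's test in $(j,j')$ finishes the proof.
\end{proof}

\begin{corollary}\label{lin}
Let $v=\cL^{-1}\Pi_\la F$ or $v=(\cL^*)^{-1}\Pi_\la F$. Then
\[
\|v\|_{S_\la}+\|v\|_{\LL}\lesssim
\begin{cases}\la^{-1/4}\|f\|_2&\text{if }F=|w|^{1/2}f,\ \|w\|_W\le1,\\ \|F\|_{L^1_tL^2_x}&\text{if }F\in L^1_tL^2_x.\end{cases}
\]
\end{corollary}

\begin{proof}
The symbols of $\cL$ and $\cL^*$ have the same modulus. Their inverses correspond to the time symbols $-ie^{-t}1_{t>0}$ and $ie^t1_{t<0}$.

Let $F=|w|^{1/2}f$. By Lemma \ref{bern} and duality, $\|\Pi_\la F\|_2\lesssim\la^{3/4}\|f\|_2$, which bounds $\nabla\cL v$. We claim that $\|v\|_Y\lesssim\la^{-1/2}\|f\|_2$. For $\la\le16$ this follows from Lemma \ref{bern}. For larger $\la$, Theorem \ref{ST} handles $P_\sigma v$ with $\la/8\le\sigma\le2\la$. By Lemma \ref{bern} and \eqref{ell}, the remainder satisfies
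\[
\|P_{\le\la/16}v\|_Y\lesssim\la^{3/4}\la^{-2}\|\Pi_\la F\|_2\lesssim\la^{-1/2}\|f\|_2 .
\]
The mass identity now gives
\[
\|v\|_{\LL}^2\le2\int|\Pi_\la F||v|\,dxdt\lesssim\|f\|_2\|v\|_Y\lesssim\la^{-1/2}\|f\|_2^2 .
\]

Let $F\in L^1_tL^2_x$. The bound for $\|v\|_Y$ is dual to the last inequality for the adjoint operator. The bound in $\LL$ follows from Duhamel's formula. Finally $\|\Pi_\la F\|_2\lesssim\la\|F\|_{L^1_tL^2_x}$, which bounds $\nabla\cL v$.
\end{proof}

\section{Balance Law and Bilinear Estimates}

The next lemma is the reason why $W$ is the right norm for the wave.

\begin{lemma}\label{wave}
Let $U=(n,m)\in H^1(\R^{1+d})$, and let $G=\cM U$ or $G=\cM^*U$. Then
\[
\|U\|_W^2+\|U\|_2^2\lesssim\int|U||G|\,dxdt .
\]
In particular, if $G\in L^2$ has compact Fourier support, then $\|U\|_W+\|U\|_2\lesssim\min\{\|G\|_{W'},\|G\|_2\}$.
\end{lemma}

\begin{proof}
The reflection $(t,x)\mapsto(-t,-x)$ exchanges $\cM$ and $\cM^*$, so let $G=\cM U$. The balance law reads
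\[
\partial_t|U|^2+\dv J+4|U|^2=2\operatorname{Re}(\overline U\cdot G),\qquad J=2c\operatorname{Re}(\overline nm),\qquad|J|\le|U|^2 .
\]
Integrating it gives the bound for $\|U\|_2$.

For the $W$ norm we must bound $\int|U|^2\varphi\,dxdt$, where $\varphi\ge0$ is continuous and $\int\varphi(t,\gamma(t))\,dt\le1$ for all $\gamma\in\Gamma$. By monotone convergence we may assume that $\varphi$ is Lipschitz with compact support. Define
\[
\Phi(t,x)=\sup\Big\{\int_t^\infty\varphi(t',\gamma(t'))\,dt':\ \gamma\in\Gamma,\ \gamma(t)=x\Big\}.
\]
Then $0\le\Phi\le1$. Translating the curves shows that $\Phi$ is Lipschitz. For $|a|\le1$ and $h>0$, concatenation of curves gives
\[
\Phi(t,x)\ge\int_0^h\varphi(t+r,x+ra)\,dr+\Phi(t+h,x+ha).
\]
Hence $\partial_t\Phi+|\nabla\Phi|\le-\varphi$ almost everywhere. Consequently
\[
\int|U|^2\varphi\le-\int\big(|U|^2\partial_t\Phi+J\cdot\nabla\Phi\big)=\int\Phi\,\big(\partial_t|U|^2+\dv J\big)\le2\int|U||G| .
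\]
The last assertion follows because $\|U\|_W$ is finite by Lemma \ref{bern}.
\end{proof}

Define the symmetric function
\[
K(\nu,\la)=K(\la,\nu)=\nu^{(d-1)/4}\la^{-1}+\nu^{3/4}\la^{-5/4}\qquad(\nu\le\la).
\]

\begin{theorem}[Dyadic estimate]\label{tri}
Let $n,u,z$ have Fourier support in $\Omega_\mu,\Omega_\nu,\Omega_\la$, respectively. Then
\[
\Big|\int nu\overline z\,dxdt\Big|\lesssim K(\nu,\la)\|n\|_{W_\mu}\|u\|_{S_\nu}\|z\|_{S_\la},
\]
and the integral vanishes unless the two largest of $\mu,\nu,\la$ are comparable.
\end{theorem}

\begin{proof}
We have $n\in L^2$ and $u,z\in L^4$, so the last statement follows from the Fourier supports. By symmetry assume $\nu\le\la$. If $\nu>2^{-10}\la$, then $K\sim\la^{-1/2}$ and the claim follows from \eqref{holder}.

Let $\nu\le2^{-10}\la$, so that $\mu\sim\la$. Split $n=n'+n''$ with $n'=Q_{\le\la/32}n$. The product $n'u$ has temporal frequencies $|\tau|^{1/2}\le\la/8$, so in its contribution we may replace $z$ by $Q_{\le\la/8}z$. By \eqref{holder}, Lemma \ref{bern} and \eqref{slow},
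\[
\Big|\int n'u\overline z\Big|\le\|n'\|_W\|u\|_Z\|Q_{\le\la/8}z\|_2\lesssim\nu^{(d-1)/4}\la^{-1}\|n\|_{W_\mu}\|u\|_{S_\nu}\|z\|_{S_\la}.
\]
On the other hand $\|n''\|_2\lesssim\la^{-2}\|\partial_tn\|_2\lesssim\la^{-1}\|n\|_{W_\mu}$. Therefore
\[
\Big|\int n''u\overline z\Big|\le\|n''\|_2\|u\|_{L^4_xL^\infty_t}\|z\|_{L^4_xL^2_t}\lesssim\nu^{3/4}\la^{-5/4}\|n\|_{W_\mu}\|u\|_{S_\nu}\|z\|_{S_\la}.\qedhere
\]
\end{proof}

We convert this into bounds for solutions by duality. Let $\widehat F\in L^2_{\rm loc}$. Denote by $N_\la(F)$ the supremum of $|\langle F,z\rangle|$ over all $z\in L^2$ with Fourier support in $\Omega_\la$ and $\|z\|_{S_\la}\le1$. Define $N'_\la(F)$ in the same way with $W_\la$ in place of $S_\la$.

\begin{lemma}\label{dual}
We have
\begin{gather}
\la^{-1}\|\Pi_\la F\|_2+\|\cL^{-1}\Pi_\la F\|_{S_\la}\lesssim N_\la(F),\label{d1}\\
\|P_\sigma\cL^{-1}\Pi_\la F\|_{\LL}\lesssim(\sigma/\la)^{3/4}N_\la(F),\label{d2}\\
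\|\cM^{-1}\Pi_\la G\|_{W_\la}\lesssim N'_\la(G).\label{d3}
\end{gather}
The left side of \eqref{d2} vanishes for $\sigma>4\la$.
\end{lemma}

\begin{proof}
Suppose $z$ has Fourier support in $\Omega_\la\cap\{|\xi|\le2\sigma\}$ with $\sigma\le\la$. By Lemma \ref{bern}, $\|z\|_{S_\la}\lesssim\la^{1/4}\sigma^{3/4}\|z\|_2$. Hence
\[
\|\Pi_\la F\|_2\lesssim\la N_\la(F),\qquad\|P_\sigma\Pi_\la F\|_2\lesssim\la^{1/4}\sigma^{3/4}N_\la(F).
\]
The first bound controls the term with $\nabla\cL$ in \eqref{d1}. The second, with \eqref{ell} and Bernstein's inequality in $t$, gives \eqref{d2} for $\sigma\le\la/16$. The remaining bounds in $Y$ and $\LL$ follow from the identity $\langle\cL^{-1}\Pi_\la F,f\rangle=\langle F,(\cL^*)^{-1}\Pi_\la f\rangle$ and Corollary \ref{lin}.

For \eqref{d3}, let $U=\cM^{-1}\Pi_\la G$. By \eqref{holder}, its norms in $W$ and $L^2$ are controlled by testing against functions $f$ with $\|f\|_{W'}\le1$ or $\|f\|_2\le1$. In both cases $\|\Pi_\la f\|_2\lesssim\la$, by Lemma \ref{bern} and duality. Put $z=(\cM^*)^{-1}\Pi_\la f$. Lemma \ref{wave} gives $\|z\|_W+\|z\|_2\lesssim1$, and the equation gives $\|\partial_tz\|_2\lesssim\la$. Thus $|\langle U,f\rangle|=|\langle G,z\rangle|\lesssim N'_\la(G)$. Finally, $\|\Pi_\la G\|_2\lesssim\la N'_\la(G)$ by Lemma \ref{bern}, and so $\|\partial_tU\|_2\lesssim\la N'_\la(G)$ by the equation.
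\end{proof}

We write $\sum^*$ for a sum restricted to triples $(\mu,\nu,\la)$ whose two largest entries are comparable. Call $(r,s_1,s_2)$ \emph{admissible} if
\[
r+s_1+s_2\ge-\tfrac12,\qquad r+\min(s_1,s_2)\ge-1,\qquad s_1+s_2>-\tfrac12,
\]
and, when $d=3$, the first two inequalities are not both equalities.

\begin{lemma}\label{sum}
If $(r,s_1,s_2)$ is admissible, then for nonnegative sequences $x,y,z$,
\[
{\sum}^*K(\nu,\la)\,\mu^{-r}\nu^{-s_1}\la^{-s_2}\,x_\mu y_\nu z_\la\lesssim\|x\|_{\ell^2}\|y\|_{\ell^2}\|z\|_{\ell^2}.
\]
\end{lemma}

\begin{proof}
If $\mu\lesssim\nu\sim\la$, the weight is $O((\mu/\la)^{s_1+s_2+1/2})$. If $\nu\ll\la\sim\mu$, put $A=r+s_2+1\ge0$ and $B=r+s_1+s_2+\frac12\ge0$. The weight is then comparable to
\[
(\nu/\la)^A\,\nu^{-B-(3-d)/4}+(\nu/\la)^{A+1/4}\nu^{-B}.
\]
The case $\la\ll\nu\sim\mu$ is symmetric. In every case the sum of the weight over the smallest frequency is bounded, since $A=B=0$ is excluded for $d=3$. Apply Cauchy--Schwarz in the other two frequencies.
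\end{proof}

\section{Proof of Proposition \ref{prop}}\label{sec:prop}

\subsection{The linear estimates}

Let $v=\zeta e^{it\Delta}P_\sigma f$, so that $\cL v=i(\zeta'+\zeta)e^{it\Delta}P_\sigma f$. For $\sigma\ge2$, Corollary \ref{lin} gives
\[
\|v_\la\|_{S_\la}\lesssim\|\zeta\|_{W^{1,1}}\|P_\sigma f\|_{L^2}.
\]
For $\sigma=1$, \eqref{emb} gives $\|v_\la\|_{S_\la}\lesssim\la^{1/4}\|\zeta\|_{H^1}\|P_1f\|_{\cH^s}$. Moreover $v_\la=0$ if $\sigma>4\la$. If $\la\gg\sigma$ we may replace $\zeta$ by $(1-Q_{\le\la/16})\zeta$, which gains any power of $\la^{-1}$. Bernstein's inequality in $t$ gives $\|\delta_hv_\la\|_{S_\la}\lesssim(|h|\la^2)^\alpha\|v_\la\|_{S_\la}$. Summing in $\sigma$ bounds the two dyadic terms of the $\bS$ norm. The other terms are immediate, since $\beta\le s$.

The same argument applies to $\zeta e^{-ct\cA}U_0$ and to its time derivative, with Lemma \ref{wave} in place of Corollary \ref{lin}. This proves (a).

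\subsection{The Schr\"odinger nonlinearity}\label{sec:S}

Normalize $\|n\|_{\bW}=\|u\|_{\bS}=1$, and put $V=\chi n$. We first note that $\|V\|_{\bW}\lesssim1$. Indeed,
\[
\|\Pi_\mu(\chi n_{\mu'})\|_{W_\mu}\lesssim\max(1,\mu'/\mu)\,\|\chi\|_{C^1}\|n_{\mu'}\|_{W_{\mu'}}.
\]
If $\mu\not\sim\mu'$, we may replace $\chi$ by $(1-Q_{\le\max(\mu,\mu')/16})\chi$ and gain any power of $\max(\mu,\mu')^{-1}$. The same applies to both terms of $\partial_tV=\chi'n+\chi\partial_tn$. It follows that
\[
\|V_\mu\|_{W_\mu}\le\mu^{-k}q_\mu,\qquad\|\delta_hV_\mu\|_{W_\mu}\le\min(1,|h|\mu)\,\mu^{-k}q_\mu\le|h|^\alpha\mu^{\alpha-k}q_\mu .
\]

Define $F=Vu:=\sum_{\mu,\nu}V_\mu u_\nu$. By \eqref{alpha} and the sentence after it, the triples
\[
(k,\,s-\alpha,\,\alpha-s),\qquad(k,\,s-2\alpha,\,2\alpha-s),\qquad(k-\alpha,\,s-\alpha,\,2\alpha-s)
\]
are admissible. Apply Theorem \ref{tri} and Lemma \ref{sum} with the first triple to $V_\mu u_\nu$. Apply them with the second and third triples to the two terms of
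\[
\delta_h(V_\mu u_\nu)=V_\mu(\cdot+h)\,\delta_hu_\nu+(\delta_hV_\mu)\,u_\nu .
\]
We obtain, with $q_\la$ independent of $h$,
\begin{equation}\label{NF}
N_\la(F)\le\la^{\alpha-s}q_\la,\qquad N_\la(\delta_hF)\le|h|^\alpha\la^{2\alpha-s}q_\la .
\end{equation}
In particular the series for $F$ converges. The same bounds show that $P_{\le N}V\,P_{\le N}u\to F$ in distributions. The partial sums of the series are $\Pi_{\le N}V\,\Pi_{\le N}u$, so $F$ is the usual product whenever Lemma \ref{product} applies or both factors have bounded spatial frequencies.

By \eqref{d1} and \eqref{NF}, the two dyadic terms in the $\bS$ norm of $v=\cL^{-1}F$ are bounded.

\smallskip
\emph{The norm $\tL H^s$.} The operators $1-Q_{\le\kappa}$ and, for $\kappa\ge2$, $Q_\kappa$ are averages of the $\delta_h$ against Schwartz kernels at scale $|h|\sim\kappa^{-2}$. So \eqref{NF} gives, for all $\kappa\ge1$,
\begin{equation}\label{NQ}
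N_\la((1-Q_{\le\kappa})F)+N_\la(Q_\kappa F)\le(\la/\kappa)^{2\alpha}\la^{-s}q_\la .
\end{equation}
Split $v_\la=v'_\la+v''_\la$, where $v'_\la=Q_{\le\la/8}v_\la$ for $\la\ge8$ and $v'_\la=0$ otherwise. By \eqref{d2}, \eqref{NF} and \eqref{NQ},
\[
\sigma^s\|P_\sigma v''_\la\|_{\LL}\le(\sigma/\la)^{s+3/4}q_\la\qquad(\sigma\le4\la).
\]
Hence $\sum_\la v''_\la$ is bounded in $\tL H^s$.

The function $v'_\la$ has spatial frequency $\sim\la$, so it remains to show that $\|v'_\la\|_{\LL}\le\la^{-s}q_\la$. If $\alpha<\frac12$, we use Bernstein's inequality in $t$, \eqref{ell}, \eqref{d1} and \eqref{NQ}:
\[
\|v'_\la\|_{\LL}\lesssim\sum_{\kappa\le\la/8}\kappa\la^{-2}\|Q_\kappa\Pi_\la F\|_2\le\sum_{\kappa\le\la/8}(\kappa/\la)^{1-2\alpha}\la^{-s}q_\la\lesssim\la^{-s}q_\la .
\]
If $\alpha\ge\frac12$, then $s+l>0$. Lemma \ref{product} applies with $(r,s_1,s_2)=(s-2,l,s)$, because $s\le l+2$ and $l\ge\frac d2-2$, and both are equalities only at the excluded point $(\frac32,-\frac12)$ for $d=3$. Thus $\|F\|_{\tL H^{s-2}}\lesssim1$. By \eqref{ell}, the operator $\cL^{-1}Q_{\le\la/8}\Pi_\la$ has a kernel of $L^1$ norm $O(\la^{-2})$. The required bound follows.

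All the pieces are continuous in $t$ and their sum converges uniformly, so $v\in C_b(\R;H^s)$.

\smallskip
\emph{The last term, when $l\ge s$.} Here $s\ge\frac12$ and $\alpha=0$, and we need $\|Vu\|_{L^2_tH^\beta}\lesssim1$. Recall that $V$ has compact support in time. If $l>\frac34$, then $\beta=l-1$ and $s>\frac12$, so Lemma \ref{product} applies with $(r,s_1,s_2)=(l-1,l,s)$. If $l\le\frac34$, then $\beta=-\frac14$. In that case Lemma \ref{bern} gives $\|u\|_{L^4_{t,x}}\lesssim\sum_\la\la^{1/4-s}\lesssim1$, and $V\in L^\infty_tH^{1/2}\subset L^\infty_tL^3_x$. Hence $Vu$ is bounded in $L^2_tL^{12/7}_x\subset L^2_tH^{-1/4}$. This proves (b).

\subsection{The wave nonlinearity}\label{sec:W}

Normalize $\|u\|_{\bS}=\|u'\|_{\bS}=1$. Let $G=(0,\nabla(u\overline{u'}))$ and $U=(n,m)=\cM^{-1}G$. By \eqref{alpha}, $\|u_\la\|_{S_\la}+\|u'_\la\|_{S_\la}\le\la^{-k-1/2}q_\la$. The triple $(-k-1,k+\frac12,k+\frac12)$ is admissible. Move the gradient onto the test function, and apply Theorem \ref{tri} and Lemma \ref{sum}. This gives
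\[
N'_\mu(G)\le\mu^{-k}q_\mu,\qquad N'_\mu(P_\sigma G)\le(\sigma/\mu)\,\mu^{-k}q_\mu .
\]
By \eqref{d3}, $\|U_\mu\|_{W_\mu}\le\mu^{-k}q_\mu$. The first component of the equation is $\partial_tn=-2n-c\dv m$. So both dyadic terms of $\|n\|_{\bW}$ are bounded. By \eqref{emb} and \eqref{d3},
\[
\sigma^k\|P_\sigma U\|_{\LL}\le\sum_{\mu\ge\sigma/4}(\sigma/\mu)^{k+1}q_\mu .
\]
Thus $U$ is bounded in $\tL H^k$ and continuous in time. This proves (c) when $l=k$.

Now let $l>k$. Then $k=s-\frac12$, $s>0$ and $\alpha=0$. We must show that $\|P_\mu U\|_{\LL}\le\mu^{-l}q_\mu$ for large $\mu$. Split $P_\mu U=U'+U''$ with $U'=Q_{\le\mu/128}P_\mu U$.

On functions with temporal frequencies $\gtrsim\mu^2$, the operator $\partial_t^{-1}$ is given by a kernel of $L^1$ norm $O(\mu^{-2})$. The equation therefore yields
\[
\|U''\|_{\LL}\lesssim\mu^{-1}\|U''\|_{\LL}+\mu^{-1}\|P_\mu(u\overline{u'})\|_{\LL}.
\]
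The first term on the right is absorbed. For the second we apply Lemma \ref{product} with $(r,s_1,s_2)=(l-1,s,s)$. This is allowed because $l\le s+1$ and $l\le2s-\frac12\le2s+1-\frac d2$, and the two conditions of the lemma are both equalities only at the excluded point $(\frac32,\frac52)$ for $d=3$. So $\|U''\|_{\LL}\le\mu^{-l}q_\mu$.

By \eqref{emb} and Lemma \ref{wave},
\[
\mu^l\|U'\|_{\LL}\lesssim\mu^{l+1}\sum_{\nu,\la}\big\|Q_{\le\mu/128}P_\mu(u_\nu\overline{u'_\la})\big\|_{W'} .
\]
By symmetry we consider only $\nu\le\la$. The terms with $\nu>2^{-10}\la$ require $\la\gtrsim\mu$. By \eqref{holder} and $l+1\le2s+\frac12$, they contribute at most
\[
\mu^{l+1}\sum_{\la\gtrsim\mu}\la^{-2s-1/2}q_\la\le\sum_{\la\gtrsim\mu}(\mu/\la)^{l+1}q_\la ,
\]
which is square summable in $\mu$.

In the terms with $\nu\le2^{-10}\la$ we have $\la\sim\mu$ and $\mu\le4\la$. The temporal frequency supports allow us to replace $u'_\la$ by $Q_{\le\la/8}u'_\la$. By \eqref{slow}, $\|Q_{\le\la/8}u'_\la\|_2\le\la^{-2-\beta}q_\la$. Here we use the $S_\la$ norm if $l<s$, and the last term of the $\bS$ norm if $l\ge s$. Also $\|u_\nu\|_Z\lesssim\nu^{1/2-s}$ by Lemma \ref{bern}. By \eqref{holder}, these terms contribute at most
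\[
q_\mu\,\mu^{l-1-\beta}\sum_{\nu\le\mu}\nu^{1/2-s}.
\]
The factor multiplying $q_\mu$ is bounded in each of three cases. If $s>\frac12$, then $l-1-\beta\le0$. If $s=\frac12$, then $l-1-\beta<0$. If $s<\frac12$, then $\beta=s-1$ and the total exponent is $l-2s+\frac12\le0$. This proves (c). \qed

\section{Proof of Theorem \ref{main}}\label{sec:main}

Let $X^{s,l}$ be the space of pairs $(u,n)\in\bS\times\bW$ with $n$ real. Then $X^{s,l}\subset X^{0,-1/2}$. For $T=c^2$, let $X(T)$ be the class of pairs whose transform \eqref{scale} is the restriction to $[0,1]$ of an element of $X^{0,-1/2}$. By Section \ref{sec:S}, the product $nE$ is well defined in this class. The class contains all solutions in $C([0,T];H^\infty)$. Indeed, these are smooth in time, and so they extend to functions in $C_c^\infty(\R;H^\infty)$.

\subsection{Existence and analyticity}

Fix a real $\zeta\in C_c^\infty(\R)$ equal to $e^{-t}$ on $[-1,1]$. For $\mathbf x=(u,n)$ and $\mathbf x'=(u',n')$ put
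\begin{gather*}
v=\tfrac12\cL^{-1}(\chi nu'+\chi n'u),\qquad U=-\cM^{-1}\big(0,\nabla\operatorname{Re}(u\overline{u'})\big),\\
\cB(\mathbf x,\mathbf x')=\Big(v-\zeta e^{it\Delta}v(0),\ \big[U-\zeta^2e^{-ct\cA}U(0)\big]_1\Big),
\end{gather*}
where $[\,\cdot\,]_1$ is the first component. By Proposition \ref{prop}, $\cB$ is a symmetric bilinear map on $X^{s,l}$, bounded uniformly in $c$. Let $(u_0,U_0)$ be the data for \eqref{red}, and set
\[
\mathbf x^0=\Big(\zeta e^{it\Delta}u_0,\ \zeta^2\Big[e^{-ct\cA}U_0+\int_0^te^{-c(t-t')\cA}(g_c,0)\,dt'\Big]_1\Big).
\]
The term containing $g_c$ is smooth in time and has spatial frequencies $\le2$. So Proposition \ref{prop}(a) and Lemma \ref{bern} give
\[
\|\mathbf x^0\|_{X^{s,l}}\lesssim\varepsilon:=\|u_0\|_{\cH^s}+\|U_0\|_{H^l}+\|g_c\|_{L^2}.
\]
There is $\varepsilon_0>0$, independent of $c$, such that for $\varepsilon<\varepsilon_0$ the equation $\mathbf x=\mathbf x^0+\cB(\mathbf x,\mathbf x)$ has a unique small solution. It is the sum of a convergent power series in $\mathbf x^0$. Keeping all components of the wave, we obtain a solution $(u,U)$ of \eqref{red}. By Proposition \ref{prop} it depends analytically on the data as an element of $C([0,1];H^s\times H^l)$.

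It remains to make $\varepsilon$ small. By \eqref{scale}, $\|g_c\|_{L^2}\lesssim c^{4-d/2}\|n_1\|_{H^{l-1}}$ and
\[
\|u_0\|_{\cH^s}^2\sim c^{3-d}\int\varpi(c\xi)^2|\widehat{E_0}|^2d\xi,\qquad
\|U_0\|_{H^l}^2\sim c^{4-d}\int\langle c\xi\rangle^{2l}\big(|\widehat{n_0}|^2+|\widehat{m_0}|^2\big)d\xi .
\]
The weights satisfy
\[
c^{3-d}\varpi(c\xi)^2\lesssim c^{3-d+2\min(s,d/4)}\langle\xi\rangle^{2s},\qquad c^{4-d}\langle c\xi\rangle^{2l}\le c^{4-d+2\min(l,0)}\langle\xi\rangle^{2l},
\]
and they tend to $0$ pointwise as $c\to0$. The powers of $c$ on the right are nonnegative. So the rescaling maps are uniformly bounded, and they tend to zero strongly by dominated convergence. Hence, for given data, one value of $c$ gives $\varepsilon<\varepsilon_0$ on a whole neighborhood. Unless $d=3$ and $l=-\frac12$, both powers are positive, and then one value of $c$ works on any given ball. Undoing \eqref{scale} yields the solution on $[0,c^2]$. For small data we can take $c=1$.

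The flow map is analytic and commutes with spatial translations. The translates of an $H^\infty$ datum depend smoothly on the translation parameter. So do the translates of the solution, which therefore lies in $C([0,T];H^\infty)$.

\subsection{Uniqueness}

Write $X=X^{0,-1/2}$. Let $\mathbf x,\mathbf x'\in X$ restrict to solutions on $[0,1]$ with the same data. Put $\mathbf y=\mathbf x+\mathbf x'$ and $\mathbf w=\mathbf x-\mathbf x'$. Uniqueness for the linear equations gives $\mathbf w=\cB(\mathbf y,\mathbf w)$ on $[0,1]$. The products are local in time, so $\cB(\mathbf y,\mathbf z)|_{[0,t]}$ depends only on $\mathbf z|_{[0,t]}$. Define
\[
D(t)=\inf\{\|\mathbf z\|_X:\ \mathbf z=\mathbf w\text{ on }[0,t]\},\qquad
[(u,n)]_r=\big\|\la^r\|u_\la\|_{S_\la}\big\|_{\ell^2}+\big\|\mu^{r-1/2}\|n_\mu\|_{W_\mu}\big\|_{\ell^2}.
\]
Since $\alpha=0$ and $k=l$ here, Sections \ref{sec:S} and \ref{sec:W} prove that
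\[
\|\cB(\mathbf y,\mathbf z)\|_X\lesssim\min\big\{[\mathbf y]_0[\mathbf z]_0,\ [\mathbf y]_1[\mathbf z]_{-1/4}\big\}.
\]
For the second bound one uses the admissible triples $(\frac12,-\frac14,0)$, $(-\frac34,1,0)$ and $(-\frac12,1,-\frac14)$.

Let $\mathbf y'=\Pi_{\le N}\mathbf y$, with $N$ so large that $[\mathbf y-\mathbf y']_0$ is small. Then choose $M$ so large that $M^{-1/4}[\mathbf y']_1$ is small. For every extension $\mathbf z$ of $\mathbf w|_{[0,t]}$ we get
\[
\|\cB(\mathbf y-\mathbf y',\mathbf z)\|_X+\|\cB(\mathbf y',(1-P_{\le M})\mathbf z)\|_X\le\tfrac12\|\mathbf z\|_X .
\]

In the remaining term $\cB(\mathbf y',P_{\le M}\mathbf z)$, multiply the forcing terms by $1_{[0,t]}$. This does not change the term on $[0,t]$. The new forcing terms $F,G$ have bounded spatial frequencies, and their $L^2_x$ norms at time $t'$ are $O(D(t'))$. Here and below the constants depend on $M,N,\mathbf y$. By Lemma \ref{bern} and ellipticity at large temporal frequencies,
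\[
\|\cL^{-1}\Pi_\la F\|_{S_\la}\lesssim\la^{-7/4}\|F\|_2,\qquad\|\cM^{-1}\Pi_\la G\|_{W_\la}\lesssim\la^{-1}\|G\|_2 .
\]
The $\tL$ norms are bounded by Duhamel's formula. Consequently
\[
D(t)\le\tfrac12D(t)+C\Big(\int_0^tD(t')^2dt'\Big)^{1/2}.
\]
Gronwall's inequality gives $D=0$. This completes the proof of part (1).

\subsection{Necessity of the conditions}

Suppose that a $C^2$ extension exists. We may assume $T\le1$. By part (1) with $c=1$, the second derivative at $0$ in a smooth direction is given by the second Picard iterate. Let $\Lambda=(-\Delta)^{1/2}$. After polarization, we obtain for $0<t\le T$
\begin{align}
\Big\|\int_0^te^{-it'\Delta}\big(\cos(t'\Lambda)n_0\cdot e^{it'\Delta}f\big)\,dt'\Big\|_{H^s}&\lesssim\|n_0\|_{H^l}\|f\|_{H^s},\label{N1}\\
\Big\|(1-P_1)\Lambda\int_0^te^{it'\Lambda}\big(e^{it'\Delta}f'\cdot\overline{e^{it'\Delta}f}\big)\,dt'\Big\|_{H^l}&\lesssim\|f'\|_{H^s}\|f\|_{H^s}.\label{N2}
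\end{align}
By linearity $n_0$ may be complex. Let $\la$ be large, and let $\theta>0$ be small and fixed.

First take $t=\theta\la^{-2}$ and
\[
\widehat{n_0}=\widehat{f'}=1_{\{\la\le|\xi|\le2\la\}},\qquad\widehat f=\langle\xi\rangle^{-2s}1_{\{|\xi|\le\la/4\}},\qquad I_\la=\int\widehat f\,d\xi\sim\|f\|_{H^s}^2 .
\]
All phases are $O(\theta)$, and $\widehat{n_0}*\widehat f=I_\la$ on $\frac54\la\le|\xi|\le\frac74\la$. So \eqref{N1} and \eqref{N2} give
\[
\la^{s-l-2}I_\la^{1/2}\lesssim1,\qquad\la^{l-s-1}I_\la^{1/2}\lesssim1 .
\]
We always have $I_\la\gtrsim1$, and $I_\la\to\infty$ if $s\le\frac d2$. Hence $l-1\le s\le l+2$, and the two corner points are excluded for $d=3$.

Next take $t=\theta$. Let $B_a=\{|\xi_1-a|\le\la^{-1},\ |\xi_\perp|\le1\}$, a set of measure $\sim\la^{-1}$, and put
\[
\widehat f=1_{B_{1/2-\la}},\qquad\widehat{f'}=1_{B_{1/2+\la}},\qquad\widehat{n_0}=1_{B_{2\la}} .
\]
The Schr\"odinger frequencies $\eta,\eta'$ that occur have $\eta_1=\frac12-\la+O(\la^{-1})$ and $\eta'_1=\frac12+\la+O(\la^{-1})$, and their other components are bounded. Therefore
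\[
|\eta'|^2-|\eta|^2-|\eta'-\eta|=O(1).
\]
So the phase in \eqref{N2} is $O(\theta)$, and so is the phase of one half-wave in \eqref{N1}. The other half-wave oscillates at rate $\sim\la$, and its contribution is smaller by a factor $O((\theta\la)^{-1})$. In both inequalities the Fourier transform of the time integral is thus $\gtrsim\theta\la^{-1}$ on a set of measure $\gtrsim\la^{-1}$ where $|\xi|\sim\la$. We obtain
\[
\la^{s-3/2}\lesssim\la^{l+s-1},\qquad\la^{l-1/2}\lesssim\la^{2s-1}.
\]
Hence $l\ge-\frac12$ and $2s\ge l+\frac12$. So $(s,l)\in\mathcal D_d$, which proves part (2). \qed

\end{document}
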